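\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\bbZ}{\mathbb Z}\nc{\bbQ}{\mathbb Q}\nc{\bbR}{\mathbb R}\nc{\bbC}{\mathbb C}
\nc{\bbF}{\mathbb F}\nc{\bbG}{\mathbb G}\nc{\bbP}{\mathbb P}
\nc{\X}{\mathbb X}\nc{\V}{\mathbb V}\nc{\RV}{\mathrm R\mathbb V}
\nc{\bR}{\mathbf R}\nc{\one}{\mathbf 1}\nc{\sT}{\mathsf T}\nc{\sY}{\mathsf Y}
\nc{\calA}{\mathcal A}\nc{\calB}{\mathcal B}\nc{\calC}{\mathcal C}\nc{\calD}{\mathcal D}
\nc{\calE}{\mathcal E}\nc{\calF}{\mathcal F}\nc{\calG}{\mathcal G}\nc{\calH}{\mathcal H}
\nc{\calK}{\mathcal K}\nc{\calL}{\mathcal L}\nc{\calO}{\mathcal O}\nc{\calS}{\mathcal S}
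\nc{\calT}{\mathcal T}\nc{\calX}{\mathcal X}\nc{\calY}{\mathcal Y}\nc{\calZ}{\mathcal Z}
\nc{\hG}{\hat G}\nc{\hB}{\hat B}\nc{\hT}{\hat T}\nc{\hU}{\hat U}\nc{\hP}{\hat P}\nc{\hK}{\hat K}
\nc{\al}{\alpha}\nc{\be}{\beta}\nc{\ga}{\gamma}\nc{\la}{\lambda}\nc{\si}{\sigma}
\nc{\Ga}{\Gamma}\nc{\La}{\Lambda}\nc{\De}{\Delta}\nc{\tW}{\widetilde W}
\nc{\Hom}{\on{Hom}}\nc{\RHom}{\on{RHom}}\nc{\End}{\on{End}}\nc{\Coh}{\on{Coh}}
\nc{\Spec}{\on{Spec}}\nc{\RG}{\mathrm R\Gamma}\nc{\re}{\on{Re}}

\title{The tame local Betti Langlands correspondence for ramified groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every connected reductive group over $\bbC(\!(t)\!)$, we identify the universal monodromic affine Hecke category, with integer coefficients and as a monoidal category, with the category of coherent complexes on the twisted Steinberg stack of the dual group. As an application, we obtain Bezrukavnikov's equivalence for twisted affine flag varieties, for every monodromy and over every coefficient field.
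\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The Kazhdan--Lusztig isomorphism does for an Iwahori subgroup what the Satake isomorphism does for a hyperspecial one. For a split group with connected center over a non-archimedean local field, it identifies the Iwahori--Hecke algebra with a specialization of the equivariant $K$-group of the Steinberg variety of the dual group \cite{KL}.

Bezrukavnikov \cite{Be} lifted this isomorphism to an equivalence between constructible sheaves on the affine flag variety and coherent sheaves on the Steinberg variety. His coefficients have characteristic zero. Positive characteristic, apart from some small primes, is treated in \cite{BR2}. Ben-Zvi and Nadler \cite{BN} conjectured a version in which the monodromy varies over the whole dual torus. This is the tame local Betti Langlands correspondence, and Dhillon and Taylor \cite{DT} proved it with integer coefficients. All of these theorems concern split groups.

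For ramified groups, the first result is the geometric Satake equivalence of Zhu \cite{Z1}. It describes equivariant perverse sheaves at a special parahoric level by the inertia invariants of the dual group, and it was extended in \cite{Ri,ALRR}. With coefficients of characteristic zero, Chen \cite{Ch} proved a derived version, and \c{C}ilo\u{g}lu \cite{Ci} described the Iwahori--Whittaker category. Dhillon, Li, Yun and Zhu \cite{DLYZ} describe the affine Hecke category of a twisted loop group by Soergel bimodules, for one monodromy at a time and in characteristic different from two. They announce a spectral description for fixed monodromy in a sequel (see also \cite[\S1.2]{Z2}).

In this paper we prove the full correspondence for ramified groups: over $\bbZ$, for all monodromies at once, and with no condition on the group. Let $G$ be a connected reductive group over $F=\bbC(\!(t)\!)$. It is quasi-split, so it is given by a pinned complex reductive group $H$ and a pinned automorphism $\si$ of finite order. Let $LG$ be its loop group and $I\subset LG$ an Iwahori subgroup. Write $I=A\ltimes I^+$, where $A$ is a torus and $I^+$ is pro-unipotent, and put $R=\bbZ[\pi_1(A)]$. Let $\calH_G$ be the stable $\infty$-category of bounded complexes of sheaves of abelian groups on $I^+\backslash LG/I^+$, in the analytic topology, such that
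\begin{itemize}
\item the support is contained in finitely many $I$-double cosets;
\item on each double coset the cohomology sheaves are locally constant, with stalks finitely generated over $R$.
\end{itemize}
It is monoidal under convolution. Its ind-completion is the universal monodromic affine Hecke category of $G$.

Let $\hG\supset\hB\supset\hT$ be the pinned dual group of $H$ over $\bbZ$. It acts by conjugation on the coset $\hG\si\subset\hG\rtimes\langle\si\rangle$. We put
\[\calX=\hB\si/\hB,\qquad \calY=\hG\si/\hG,\qquad \calS=\calX\times_\calY\calX,\]
and call $\calS$ the twisted Steinberg stack. The bounded derived category $\Coh(\calS)$ is monoidal under convolution, and $\Ga(\calX,\calO)=R$.

\begin{thm}\label{main}
There is an equivalence of $\bbZ$-linear monoidal $\infty$-categories
\[\calH_G\simeq\Coh(\calS),\]
which is the identity on the endomorphism ring $R$ of the unit. It sends the costandard sheaf of a dominant translation $t_\la$ to the line bundle $\calO(\la)$ on the diagonal. It sends the tilting sheaf of a finite simple reflection $s$ to the structure sheaf of $\calX\times_{\hP_s\si/\hP_s}\calX$, where $\hP_s$ is the corresponding $\si$-stable parabolic subgroup.
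\end{thm}

Let $k$ be a field or $\bbZ$. A ring homomorphism $\chi:R\to k$ defines a rank one local system on $I$, and also a fiber $\calX_\chi$ of $\calX_k\to\Spec(R\otimes k)$.

\begin{cor}\label{flag}
For all $\chi,\chi':R\to k$ there are equivalences
\begin{align*}
D^b_c(I^+\backslash LG/(I,\chi),k)&\simeq\Coh(\calX_k\times_{\calY_k}\calX_\chi),\\
D^b_c((I,\chi')\backslash LG/(I,\chi),k)&\simeq\Coh(\calX_{\chi'}\times_{\calY_k}\calX_\chi),
\end{align*}
where the fiber products are derived.
\end{cor}

Ramified groups show several features that split groups do not. The automorphism group of the point $\si\in\calY$ is the group $\hG^\si$ of \cite{Z1}. It may be disconnected, and for odd unitary groups it is not smooth at the prime $2$. For example, if $G$ is the ramified $\on{PU}_3$, then $\calY$ is the stack of bilinear forms of rank three and determinant one. The fiber of $\calX\to\calY$ over a symmetric form is a conic, which becomes a double line in characteristic two. Moreover, the two simple reflections of this group give different walls in $\Spec R=\bbG_m$, namely $\{\pm1\}$ and $\{1\}$. They correspond to the two types of special parahoric subgroups discussed in \cite{Z1}.

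\medskip

The proof goes as follows. We list four properties of a monoidal category which determine it up to equivalence, and we verify them on both sides. The last property is the existence of a monoidal functor to bimodules over an explicit graded ring $\bR$, built from a twisted Coxeter element $c\si$. For $\calH_G$ this functor is a Whittaker integral, and $c\si$ appears as the type of the torus centralizing the Whittaker character. For $\Coh(\calS)$ it is restriction to the Bruhat cell of $c\si$. The remaining work is on the coherent side. It consists of a calculation in relative rank one and an estimate on weights. The estimate gives both the vanishing of Ext groups and the braid relations, uniformly over $\bbZ$.

\begin{rmk}
(i) The description of tilting sheaves by a Whittaker functor is due to Bezrukavnikov and Yun \cite{BY}, following Soergel. Betti versions are in \cite{LNY,Ta,EE}. The stabilizer of the Whittaker character is used in \cite{DLYZ} to handle the components of $LG$. The idea of comparing the two sides through the bimodules of Abe \cite{Ab} and the Steinberg section is taken from \cite{BR2}. Our rank one kernels are twisted forms of those of \cite{BR1}, and the weight estimate is modeled on the quantization theorems of \cite{TW,HL}.

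(ii) We use neither the geometric Satake equivalence nor central sheaves. Thus for $\si=1$ we get a new proof that the equivalence of \cite{DT} exists. On the other hand, we do not prove that our equivalence is compatible with the central functor of \cite{Z1}, and we do not treat residue fields other than $\bbC$.
\end{rmk}

The paper is organized as follows. In \S\ref{reminder} we fix the combinatorics, and in \S\ref{unique} we prove the uniqueness theorem. Its hypotheses are verified for $\calH_G$ in \S\ref{loop}, and for $\Coh(\calS)$ in \S\S\ref{rankone}--\ref{slice}. Corollary \ref{flag} is proved in \S\ref{application}.

\medskip

\noindent{\bf Notations.} All functors on sheaves are derived. Invariants and coinvariants of $\si$ are written $M^\si$ and $M_\si$. In a stable monoidal category, $\star$ is the product, $\one$ is the unit, and $\one/r$ is the cone of $r\in\End(\one)$. We write $\Hom^n(\calF,\calG)=\Hom(\calF,\calG[n])$. A set of objects \emph{generates} a category if it lies in no proper thick subcategory. The group $\hB$ contains the negative root subgroups, and $\hB^+=\hT\hU^+$ is the opposite Borel subgroup.

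\section{Reminders on the Iwahori--Weyl group}\label{reminder}

Let $\X$ be the character lattice of $\hT$, and let $Q\subset P\subset\X_\bbQ$ be the root and weight lattices of $\hG$. We write $x\mapsto\bar x$ for the projection $\X\to P$. Let $W$ be the Weyl group of $\hG$. Then $W_0=W^\si$ is a Coxeter group, and its set $S_0$ of simple reflections is indexed by the $\si$-orbits of simple roots.

For $s\in S_0$, choose a root $\al_s$ in the corresponding orbit, and let $a_s\in\X^\si$ be the sum of the orbit. The orbit spans a root system $A_1^d$ or $A_2^d$. We say that $s$ has type $A_1$ or $A_2$, and put $m_s=1$ or $2$ accordingly. Let $\La=\X_\si$, let $\bar\al_s\in\La$ be the image of $\al_s$, and let $\bar\al_s^\vee$ be $m_s$ times the sum of the coroots in the orbit. Then $s\la=\la-\langle\la,\bar\al_s^\vee\rangle\bar\al_s$ for $\la\in\La$, and the $\bar\al_s$ are the simple roots of a reduced root system $\Sigma$ with Weyl group $W_0$.

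The Kottwitz homomorphism and the pinning identify the Iwahori--Weyl group of $G$ with $\tW=\La\rtimes W_0$ (see \cite{PR} and its appendix). Let $\mathfrak a$ be the alcove on which $0<\be^\vee<1$ for all $\be\in\Sigma^+$. The set $S$ of reflections in its walls consists of $S_0$ and the elements $t_\theta s_\theta$, where $\theta$ is the dominant short root of a component of $\Sigma$. We choose $I$ so that its simple reflections are $S$. The elements of length zero form a subgroup $\Omega\simeq(\X/Q)_\si=\pi_0(LG)$.

We have $\pi_1(A)=\X^\si$, so $R=\bbZ[\X^\si]$. Put
\[d_s=1-e^{m_sa_s}\quad(s\in S_0),\qquad d_{t_\theta s_\theta}=1-e^{va_s}\quad(\theta=v\bar\al_s,\ v\in W_0).\]
For every $s\in S$, the exponent in $d_s$ is a coroot of the reductive quotient of the parahoric subgroup $I\cup IsI$. Indeed, after conjugating by $W_0$, this is a statement about a Weil restriction of $\on{SL}_2$ or of the ramified $\on{SU}_3$. In the first case both maximal parahoric subgroups have reductive quotient $\on{SL}_2$. In the second case the one defined by the pinning has reductive quotient $\on{SO}_3$, and the other has $\on{SL}_2$.

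\medskip

Next we define the ring $\bR$. Number the chosen roots $\al_1,\dots,\al_n$. Let $r_j\in W$ be the reflection in $\al_j$, and let $c=r_1\cdots r_n$. For $J\subset\{1,\dots,n\}$ let $c_J$ be the corresponding subword. Then
\begin{equation}\label{fixed}
\X_\bbQ^{c_J\si}=\{\eta\in\X^\si_\bbQ\mid\langle\eta,\al_j^\vee\rangle=0\text{ for }j\in J\}.
\end{equation}
Indeed, if $c_J\si\eta=\eta$, then $\si\eta-\eta$ lies in the span of the $\al_j$. This span meets $(1-\si)\X_\bbQ$ trivially, so $\si\eta=\eta=c_J\eta$.

Let $\Ga=\X\oplus P^\si$. We define an action of $W_0$ on $\Ga$ and a $W_0$-invariant map $\deg:\Ga\to\X$ by
\[w(x,p)=(x+wp-p,wp),\qquad\deg(x,p)=(1-c\si)(x-p).\]
We embed $\X^\si$ in $\Ga$ equivariantly by $x\mapsto(x,\bar x)$.

\begin{lem}\label{exact}
The sequence $0\to\X^\si\to\Ga\xrightarrow{\deg}\X\to\Omega\to0$ is exact.
\end{lem}
\begin{proof}
By \eqref{fixed}, $\deg(x,p)=0$ means that $x$ is $\si$-invariant and $\bar x=p$. Pairing with the $\al_j^\vee$ identifies $P^\si$ with $\bbZ^n$, and then $1-c:P^\si\to\bigoplus\bbZ\al_j$ is unitriangular, hence bijective. Since $c$ acts trivially on $\X/\bigoplus\bbZ\al_j$, the image of $\deg$ is $(1-\si)\X+\sum\bbZ\al_j=(1-\si)\X+Q$.
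\end{proof}

Let $\bR=\bbZ[\Ga]$. It is an $\X$-graded ring with degree zero part $R$, and $\tW$ acts on it through $W_0$. For $w\in\tW$, let $\bR_w$ be the graded $\bR$-bimodule which is free as a left module on one generator $m$, with $mr=w(r)m$, where the degree of $m$ lifts the class of $w$ in $\Omega$. By Lemma \ref{exact}, its isomorphism class does not depend on the lift.

We will also need the Bernstein presentation of the braid group. As $\La$ may have torsion, we include a proof, by the method of alcove walks (cf. \cite{Go}).

\begin{lem}\label{Bernstein}
Suppose given, in some group, elements $\sT_s$ $(s\in S_0)$ satisfying the braid relations, and a homomorphism $\la\mapsto\sY^\la$ from $\La$, such that
\[\sT_s\sY^\la=\sY^\la\sT_s\ \text{ if }\langle\la,\bar\al_s^\vee\rangle=0,\qquad \sY^\la=\sT_s\sY^{s\la}\sT_s\ \text{ if }\langle\la,\bar\al_s^\vee\rangle=1.\]
Then the $\sT_s$ extend to a family $(\sT_w)_{w\in\tW}$ with $\sT_x\sT_y=\sT_{xy}$ whenever $\ell(xy)=\ell(x)+\ell(y)$, and with $\sT_{t_\la}=\sY^\la$ for dominant $\la$. Moreover, for each $\theta$ there are $s,s_1,\dots,s_l\in S_0$ such that $\theta=s_1\cdots s_l\bar\al_s$ and $\sT_{t_\theta s_\theta}$ is the conjugate of $\sY^{\bar\al_s}\sT_s^{-1}$ by $\sT_{s_1}\cdots\sT_{s_l}$.
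\end{lem}
\begin{proof}
For $x=t_\la v$ put $E_x=\sY^\la(\sT_{v^{-1}})^{-1}$. For $a\in\Omega\cup(S\setminus S_0)$ put $\sT_a=E_a$. We claim that $E_{xa}=E_x\sT_a$ if $a\in\Omega$, or if $a\in S$ and $xa\mathfrak a$ lies on the positive side of the wall separating it from $x\mathfrak a$.

We may assume $x=v\in W_0$. For $a\in S_0$ the condition says that $va<v$, and the claim is clear. Otherwise write $a=t_\mu u$. If $a=t_\theta s_\theta$, the condition says that $v\theta>0$. We use induction on $\ell(v)$. Let $v=sv'>v'$. The condition holds for $v'$, so it suffices to show that $\sT_s^{-1}E_{v'a}=E_{sv'a}$. The root $\be=v'^{-1}\bar\al_s$ is positive and $v\be<0$, so $\be\ne\theta$ if $a=t_\theta s_\theta$. Hence $0<\be^\vee<1$ on $a\mathfrak a$. So either $\langle\mu,\be^\vee\rangle=0$ and $u^{-1}\be>0$, or $\langle\mu,\be^\vee\rangle=1$ and $u^{-1}\be<0$. Write $v'a=t_\la z$. In the first case $\langle\la,\bar\al_s^\vee\rangle=0$ and $sz>z$. In the second $\langle\la,\bar\al_s^\vee\rangle=1$ and $sz<z$. In each case the identity follows from the corresponding relation.

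Now let $w=a_1\cdots a_l$ with $a_i\in S\cup\Omega$ and $\ell(w)=\sum\ell(a_i)$. Fix $y\in\mathfrak a$ and $v\in W_0$ with $v(wy-y)$ dominant. A minimal gallery from $v\mathfrak a$ to $vw\mathfrak a$ crosses every wall in the positive direction. Therefore $\sT_{a_1}\cdots\sT_{a_l}=E_v^{-1}E_{vw}$, which depends only on $w$. This defines $\sT_w$. For a dominant translation we can take $v=1$.

Finally, let $\be$ be a positive short root which is not simple. There is $s\in S_0$ with $\langle\be,\bar\al_s^\vee\rangle=1$, and for $\be'=s\be$ we have $\ell(s_\be)=\ell(s_{\be'})+2$. So $\sY^\be\sT_{s_\be}^{-1}=\sT_s(\sY^{\be'}\sT_{s_{\be'}}^{-1})\sT_s^{-1}$. Starting from $\theta$ and iterating gives the last assertion.
\end{proof}

\section{Hecke structures and their uniqueness}\label{unique}

Let $\calC$ be a small, idempotent complete, $\bbZ$-linear stable monoidal $\infty$-category.

\begin{dfn}
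A \emph{Hecke structure} on $\calC$ consists of an isomorphism $R\simeq\End(\one)$, invertible objects $\De_w$ $(w\in\tW)$, and a lax monoidal cohomological functor $\V$ from the homotopy category of $\calC$ to graded $\bR$-bimodules. We put $\nabla_w=(\De_{w^{-1}})^{-1}$ and require the following.
\begin{enumerate}
\item[(H1)] The $\De_w$ generate $\calC$, $\De_e=\one$, and $\De_x\star\De_y\simeq\De_{xy}$ if $\ell(xy)=\ell(x)+\ell(y)$.
\item[(H2)] For $s\in S$ there is a triangle $\De_s\to\nabla_s\to\one/d_s$.
\item[(H3)] $\Hom^n(\De_w,\one)=0$ unless $w=e$ and $n=0$.
\item[(H4)] The unit map $\bR\to\V(\one)$ is an isomorphism, under which $\End(\one)=R$ acts by multiplication. We have $\V(\De_w)\simeq\bR_w$, and $\V(\De_w[n])=0$ for $n\ne0$. The map $\V(\De_w)\otimes_\bR\V(\calG)\to\V(\De_w\star\calG)$ is an isomorphism for all $\calG$.
\end{enumerate}
\end{dfn}

\begin{thm}\label{uniqueness}
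Any two categories with Hecke structures are monoidally equivalent, by an equivalence which is the identity on $R$ and matches the objects $\De_w$.
\end{thm}

In the rest of this section we fix a Hecke structure on $\calC$.

\begin{lem}\label{orth}
$\RHom(\De_x,\nabla_y)$ is $R$ if $x=y$, and zero otherwise.
\end{lem}
\begin{proof}
For $y\in\Omega$ this is (H3). Otherwise choose $s$ with $ys<y$, so that the complex is $\RHom(\De_x\star\De_s,\nabla_{ys})$. If $xs>x$, this equals $\RHom(\De_{xs},\nabla_{ys})$. If $xs<x$, we get the same answer from the triangle $\De_x\star\De_s\to\De_{xs}\to\De_x\star\one/d_s$, because $x\ne ys$. We conclude by induction on $\ell(y)$.
\end{proof}

We say that an object has a $\De$-flag if it is an iterated extension of objects $\De_w$, and likewise for $\nabla$. For $s\in S$, an \emph{$s$-tilting object} is an object $\calE$ with triangles
\[\De_s\to\calE\to\one,\qquad\one\to\calE\to\nabla_s\]
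such that the composite $\one\to\calE\to\one$ is a unit times $d_s$. By (H2), the fiber product of $\nabla_s$ and $\one$ over $\one/d_s$ is one. Such objects are dualizable, and their duals are again $s$-tilting. Let $\calT\subset\calC$ be the smallest full additive monoidal subcategory containing them and the $\De_\omega$, $\omega\in\Omega$. It is rigid.

\begin{lem}\label{formal}
Objects of $\calT$ have $\De$-flags and $\nabla$-flags. As a monoidal category, $\calC$ is the idempotent completion of the $\infty$-category $K^b(\calT)$ of bounded complexes in $\calT$.
\end{lem}
\begin{proof}
Let $\calE$ be $s$-tilting. Then $\De_w\star\calE$ has a $\De$-flag, by the first triangle if $ws>w$ and by the second if $ws<w$. The same holds for $\nabla$, with the two triangles exchanged. This proves the first assertion. By Lemma \ref{orth}, $\Hom^n$ vanishes on $\calT$ for $n\ne0$, so $\calT$ is an ordinary monoidal category. It generates $\calC$ by (H1). Hence the ind-completion of $\calC$ is the derived category of $\calT$-modules, with the Day convolution. Now pass to compact objects.
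\end{proof}

It remains to describe $\calT$. Let $K$ be the fraction field of $R$. Following \cite{Ab}, let $\calB$ be the category of graded $\bR$-bimodules $M$, finite free on the left, together with a decomposition $K\otimes_RM=\bigoplus_{w\in\tW}M_w$ into graded sub-bimodules, such that $mr=w(r)m$ for $m\in M_w$. Morphisms preserve the grading and the decomposition. The category $\calB$ is monoidal, with $(M\otimes_\bR M')_w=\bigoplus_{xy=w}M_x\otimes M'_y$. We regard $\bR_w$ as an object concentrated in the component $w$.

\begin{lem}\label{lift}
On objects with $\De$-flags, $\V$ lifts to a functor to $\calB$ which turns triangles into short exact sequences. Its restriction to $\calT$ is monoidal.
\end{lem}
\begin{proof}
Exactness follows from (H4). By induction on the flag of $\calF$, so does the isomorphism $\V(\calF)\otimes_\bR\V(\calG)\simeq\V(\calF\star\calG)$ for $\calF,\calG$ with $\De$-flags.

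The ring $R$ acts on every object on the left and on the right. Since $\De_w$ is invertible, each action identifies $\End(\De_w)$ with $R$, and by (H4) the two identifications differ by $w$. Let $\calC_K$ be obtained from the homotopy category of $\calC$ by applying $K\otimes_R-$ to all Hom groups. In $\calC_K$ the nonzero elements of $R$ also act invertibly on the right, so $\calC_K$ is monoidal. There $\De_s\simeq\nabla_s$. Hence, in $\calC_K$, we have $\De_w\simeq\nabla_w$ and $\De_x\star\De_y\simeq\De_{xy}$ for all $w,x,y$. The natural map
\[\bigoplus_w\Hom_{\calC_K}(\De_w,\calF)\otimes_R\V(\De_w)\longrightarrow K\otimes_R\V(\calF)\]
is an isomorphism for $\calF=\De_y[n]$ by Lemma \ref{orth}, and so for all $\calF$. This is the required decomposition. It is compatible with products because $\De_x\star\De_y\simeq\De_{xy}$ in $\calC_K$.
\end{proof}

\begin{prop}\label{Soergel}
The functor $\V:\calT\to\calB$ is fully faithful. It sends every $s$-tilting object to
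\[B_s=\{(f,g)\in\bR_e\oplus\bR_s\mid f\equiv g\bmod d_s\},\]
where $\bR_e$ and $\bR_s$ are identified with $\bR$ as graded left modules.
\end{prop}
\begin{proof}
A monoidal functor preserves duals. So it suffices to show that $\Hom(\calF,\one)\simeq\Hom_\calB(\V\calF,\bR)$ when $\calF$ has a $\De$-flag. Since $\Hom^1(\De_w,\one)=0$ for all $w$, there is a triangle $\calF'\to\calF\to\one^{\oplus l}$ in which $\calF'$ has a $\De$-flag not involving $\De_e$. Then $\Hom(\calF',\one)=0$. Also $\Hom_\calB(\V\calF',\bR)=0$, because $(\V\calF')_e=0$. So we are reduced to $\calF=\one$, where both sides are $R$.

Let $\calE$ be $s$-tilting. The submodules $\V(\De_s)$ and $\V(\one)$ of $\V(\calE)$ meet in zero, and the quotient by their sum is $\bR/d_s$. So $\V(\calE)$ is the fiber product of $\bR\to\bR/d_s$ and some surjection $\bR_s\to\bR/d_s$. The surjection sends the generator to a unit of $R/d_s$, and it is enough to lift this unit to $R^\times$. Write $d_s=1-e^a$. As $a$ is a coroot, $\X^\si/\bbZ a$ is isomorphic to $\bbZ^l$ or $\bbZ^l\times\bbZ/2$. In both cases the units of the group ring are the group elements and their negatives. (In the second case the ring consists of pairs of Laurent polynomials congruent modulo $2$.) These units lift.
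\end{proof}

\begin{proof}[Proof of Theorem \ref{uniqueness}]
By Proposition \ref{Soergel}, $\calT$ is the full additive monoidal subcategory of $\calB$ spanned by the $B_s$ and the $\bR_\omega$. This does not depend on $\calC$, and Lemma \ref{formal} gives the equivalence. It matches the $\De_\omega$. It also matches the $\De_s$, since $\De_s$ is the fiber of a generator of $\Hom(\calE,\one)\simeq R$. So it matches all $\De_w$.
\end{proof}

\section{Construction of the functor $\V$ for the loop group}\label{loop}

We refer to \cite[\S2]{Ta} and \cite{EE,DT} for the formalism of universal monodromic sheaves. We normalize the convolution by
\[(\calF\star\calG)(g)=\RG_c\bigl(h\in LG/I^+,\ \calF(h)\otimes\calG(h^{-1}g)\bigr)[2\dim A].\]
Let $\mathbf e:\X^\si_\bbC\to A$ be the universal covering $\xi\mapsto\exp(-2\pi i\xi)$. The unit is $\one=\mathbf e_!\bbZ$, and the deck transformations identify $\End(\one)$ with $R$. On $IwI/I^+\simeq\bbC^{\ell(w)}\times A$, let $\calL_w$ be the local system given by the regular representation of $\pi_1$. Let $\De_w$ be the $!$-extension of $\calL_w[\ell(w)]$.

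The properties (H1)--(H3) are standard. The $\De_w$ generate because $R$ is regular. They are multiplicative when lengths add, and the inverse $\nabla_w$ of $\De_{w^{-1}}$ is the $*$-extension of $\calL_w[\ell(w)]$. The proofs in \cite[\S2]{Ta} use only the Bruhat decomposition and the reductive quotients of the groups $I\cup IsI$, so they apply here. In $(I\cup IsI)/I^+$, a small loop around the closed stratum represents a coroot. So the stalk of $\nabla_s$ on that stratum is $R/d_s$, in degree zero, which gives (H2). Finally, (H3) holds by adjunction.

To construct $\V$, let $U^-\subset LG$ be the unipotent radical of the opposite Iwahori subgroup. We will use the Birkhoff decomposition $LG=\bigsqcup_wU^-wI$. The cosets with $w\in\Omega$ are open, and $U^-\times I\to LG$ is an open embedding. This follows from the corresponding facts for Kac--Moody groups \cite{Ku}, by \cite[\S9]{PR}.

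Let $z$ be the projection of $\X_\bbQ$ onto the invariants of $W\rtimes\langle\si\rangle$. Define
\[\xi:\Ga\to\X_\bbQ^\si,\qquad\xi(x,p)=p+z(x).\]
This map is $W_0$-equivariant, and it is the identity on $\X^\si$.

\begin{lem}\label{cyclic}
There are a character $\psi:U^-\to\bbC$, nontrivial on every negative simple affine root subgroup, and a homomorphism $\X\to LG$, $\ga\mapsto\dot\ga$, such that
\begin{enumerate}
\item[(i)] $\dot\ga$ normalizes $I^+$, $A$ and $U^-$, and fixes $\psi$;
\item[(ii)] $\dot\ga$ and $\ga$ have the same class in $\Omega$;
\item[(iii)] if $\ga=\deg(x,p)$, then $\dot\ga$ is central and equals $\mathbf e(\xi(x,p))$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\varsigma$ be the automorphism $t^q\mapsto e^{2\pi iq}t^q$ of the field $\bar F$ of Puiseux series, so that $G(F)=\{g\in H(\bar F)\mid\varsigma g=\si g\}$. We pass to the principal realization \cite[Ch. 8]{Kac}. For a suitable $x_0\in\X^\si_\bbQ$, conjugation by $t^{x_0}$ identifies $G(F)$ with
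\[\{g\in H(\bar F)\mid\varsigma g=\vartheta g\},\qquad\vartheta=\on{Ad}(\exp2\pi ix_0)\circ\si,\]
with the following properties. The group $I^+$ consists of the $g$ which are regular at $t=0$ with value $1$. The group $U^-$ consists of the polynomials in negative powers of $t$ with value $1$ at $\infty$. The torus $A$ is the neutral component of the group of constant elements. In each $F$-simple factor, the simple affine root vectors are $t^{1/m}\epsilon_j$, with $\epsilon_j\in\on{Lie}H$ and $m$ independent of $j$.

Let $\epsilon=\sum\epsilon_j$, summed over all factors. Define $\psi$ on each factor as the Killing pairing of $\epsilon$ with the coefficient of $t^{-1/m}$. The cyclic element $\epsilon$ is regular semisimple \cite[Ch. 14]{Kac}. Its centralizer $C$ is a $\vartheta$-stable maximal torus of $H$. Conjugating $C$ to the pinned torus identifies its cocharacter lattice with $\X$, and then $\vartheta$ acts by an element of $W\si$.

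We can arrange that this element is $c\si$. Indeed, on an absolutely simple factor, $m$ is the twisted Coxeter number, and $\epsilon$ is a regular eigenvector with eigenvalue $e^{2\pi i/m}$. By \cite[Theorems 6.4 and 7.6]{Sp}, the elements of $W\si$ having such an eigenvector form a single $W$-conjugacy class, which contains $c\si$. If $\si$ permutes $d$ simple factors cyclically, the class of an element of $W\si$ is determined by that of its $d$th power on one factor, and we apply the same argument to $\vartheta^d$.

Write $\ga\in\X$ uniquely as $z(\ga)+(1-c\si)\eta$ with $\eta\in\X_\bbQ$ and $z(\eta)=0$. This is possible by \eqref{fixed}. Put
\[\dot\ga=t^{z(\ga)}\exp(2\pi i\eta)\in C(\bar F).\]
Then $\varsigma(\dot\ga)\vartheta(\dot\ga)^{-1}=\exp(2\pi i\ga)=1$, so $\dot\ga\in G(F)$. The first factor of $\dot\ga$ is central, and the second is constant and centralizes $\epsilon$. This gives (i). The class of a twisted loop in $\Omega=\pi_1(H)_\si$ is found by lifting it to a path in the universal cover of $H$, and comparing the end point with the $\vartheta$-transform of the starting point. For $\dot\ga$ the difference is $z(\ga)+\eta-c\si\eta=\ga$. This gives (ii). If $\ga=\deg(x,p)$, then $z(\ga)=0$ and $\eta=x-\xi(x,p)$. So $\dot\ga=\exp(-2\pi i\xi(x,p))\in C$. This element is central in $H$ because $p\in P$. Hence it is not moved when we conjugate $C$ to the pinned torus, and (iii) follows.
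\end{proof}

Let $N=\X\ltimes U^-$, and let $\iota:N\to LG$ be the homomorphism $(\ga,u)\mapsto\dot\ga u$. We extend $\psi$ to $N$ by $\psi(\ga,u)=\psi(u)$. Define
\[\RV(\calF)=\RG_c\bigl(\{n\in N\mid\re\psi(n)\ge0\},\ \iota^*\calF\bigr),\qquad\V=H^0\RV.\]
This complex is graded by $\pi_0(N)=\X$. On each component of $N$, the support of $\iota^*\calF$ is finite dimensional.

\begin{prop}\label{constructible}
The functor $\V$ satisfies {\rm(H4)}. Thus $\calH_G$ has a Hecke structure.
\end{prop}
\begin{proof}
\emph{Step 1: the lax monoidal structure.} Put
\[M=\RG_c\bigl(\{(n_1,n_2)\in N^2\mid\re\psi(n_1n_2)\ge0\},\ \iota^*\calF\boxtimes\iota^*\calG\bigr).\]
Restriction to the closed subset where both $\re\psi(n_i)\ge0$ gives a map $M\to\RV(\calF)\otimes\RV(\calG)$. We claim that it is an isomorphism. Rescaling $t^{-1/m}$ in each factor defines an action of $\bbR_{>0}$ on $U^-$, which dilates $\psi$ and preserves the intersections with the $I$-double cosets. So $(\re\psi)_!\iota^*\calF$ is constant on each of the two open half lines \cite[\S3.7]{KS}, and likewise for $\calG$. The complement of the closed positive quadrant in $\{y_1+y_2\ge0\}\subset\bbR^2$ has two components. Each lies in an open quadrant and is homeomorphic to a closed half plane. A closed half plane has no compactly supported cohomology, and the claim follows.

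Now consider the map
\[N\times\X^\si_\bbC\to LG/I^+,\qquad(n_1,\xi)\mapsto h=\iota(n_1)\mathbf e(\xi).\]
It is a Galois covering of the open set $\iota(N)I/I^+$. Its group is $\{(\ga,\xi)\mid\dot\ga=\mathbf e(\xi)\}$. By Lemmas \ref{exact} and \ref{cyclic}, $(\deg,\xi)$ is an isomorphism from $\Ga$ onto this group.

The complex $\RV(\calF\star\calG)$ is the compactly supported cohomology of $\calF(h)\otimes\calG(h^{-1}\iota(n))[2\dim A]$ over the pairs $(h,n)$ with $\re\psi(n)\ge0$. Pull this sheaf back to the covering, and write $n=n_1n_2$. The pullback is constant along $\X^\si_\bbC$, so its compactly supported cohomology is $M$. The trace map of the covering therefore gives
\begin{equation}\label{lax}
\RV(\calF)\otimes\RV(\calG)\simeq M\longrightarrow\RV(\calF\star\calG).
\end{equation}
This is associative. Indeed, restriction maps and trace maps are transitive, so for three factors both composites are given by the same construction on $N^3$.

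The complex $\RV(\one)$ is the sum of the stalks of $\mathbf e_!\bbZ$ at the points $\dot\ga$. Under \eqref{lax} it is the group ring $\bR$. Its left and right actions on $\V(\calF)$ are given by parallel transport along the paths $\tau\mapsto\mathbf e(\tau\xi)g$ and $\tau\mapsto g\mathbf e(\tau\xi)$, $0\le\tau\le1$. So $\V$ is a lax monoidal functor to graded $\bR$-bimodules, with the required unit.

\emph{Step 2: the other cosets do not contribute.} Let $h\in uwI$ with $u\in U^-$ and $\ell(w)>0$. There is a simple affine root $\al$ with $w^{-1}U_{-\al}w\subset I^+$. The group $U'=uU_{-\al}u^{-1}$ lies in $U^-\cap hI^+h^{-1}$, and $\psi:U'\to\bbC$ is an isomorphism. Thus $N=U'\times\ker\psi$, and the sheaf $n\mapsto\calG(h^{-1}\iota(n))$ is pulled back from $\ker\psi$. Its compactly supported cohomology over $\{\re\psi\ge0\}$ vanishes, because this set is the product of a closed half plane with $\ker\psi$. Hence only $h\in\iota(N)I$ contributes to $\RV(\calF\star\calG)$, which is therefore the group homology of $\Ga$ with coefficients in $M$. In particular, suppose that $\RV(\calF)$ is a free right $\bR$-module placed in degree zero. Then $H^j(M)=\V(\calF)\otimes_\bbZ\V(\calG[j])$ is an induced $\Ga$-module, and $\V(\calF)\otimes_\bR\V(\calG)\simeq\V(\calF\star\calG)$ for all $\calG$.

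\emph{Step 3: the standard sheaves.} By Step 2 it suffices to show that $\RV(\De_w)\simeq\bR_w$ for $w\in\Omega\cup S$. For $w\in\Omega$, the set $\iota^{-1}(IwI)$ consists of the points $(\ga,1)$ with $\ga\mapsto w$. For $w=s_\al\in S$, it consists of one copy of $U_{-\al}\setminus\{1\}$ for each $\ga\in\deg\Ga$. The part of each copy where $\re\psi\ge0$ is homeomorphic to $[0,\pi]\times\bbR$, whose compactly supported cohomology is $\bbZ[-1]$. In both cases $\RV(\De_w)$ lies in degree zero and is free of rank one as a left $\bR$-module, with the correct grading. The paths $g\mathbf e(\tau\xi)$ and $\mathbf e(\tau w\xi)g$ have the same image under the homotopy equivalence $IwI/I^+\to A$. So the two actions differ by $w$.
\end{proof}

\section{The twisted Steinberg stack in relative rank one}\label{rankone}

We turn to the coherent side. For a stack with an action of $\si$, let $L_\si$ denote its derived fixed point stack. This operation commutes with fiber products, and $L_\si(B\hG)=\hG\si/\hG$. So $\calS=L_\si(\hB\backslash\hG/\hB)$. Only the $\si$-stable Bruhat cells contribute to it. Choose $\si$-fixed lifts $\dot w$ of the elements $w\in W_0$, and put $\hB_w=\hB\cap\dot w\hB\dot w^{-1}$. Then $\calS$ is stratified by
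\[\calS_w=\hB_w\si/\hB_w,\qquad w\in W_0.\]
The strata are smooth of relative dimension zero over $\bbZ$, as are $\calX$ and $\calY$. So the derived stack $\calS$ is classical, and is a flat local complete intersection over $\bbZ$.

The convolution is $\calF\star\calG=\on{pr}_{13*}(\on{pr}_{12}^*\calF\otimes\on{pr}_{23}^*\calG)$. Its unit is $\delta_*\calO$, where $\delta:\calX\to\calS$ is the diagonal. A character $\la$ of $\hB$ defines a line bundle $\calO(\la)$ on $\calX$, which we also regard as an object of $\Coh(\calS)$ through $\delta_*$. The characters of $\hT$ define invertible functions on $\hB\si$, whose weights fill up $(1-\si)\X$. So the isomorphism class of $\calO(\la)$ depends only on the image of $\la$ in $\La$.

Fix $s\in S_0$. Let $\calY_s=\hP_s\si/\hP_s$, let $\pi:\calX\to\calY_s$ be the projection, and let $Z=\calX\times_{\calY_s}\calX\subset\calS$, with projections $p,q:Z\to\calX$. Like $\calS$, the stack $Z$ is a local complete intersection. Its irreducible components are the diagonal and the closure $Z'$ of $\calS_s$. We put
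\[\Theta_s=\calO_Z,\qquad\De_s=\ker(\calO_Z\to\delta_*\calO),\qquad\nabla_s=\calO_{Z'}.\]
On $Z'$ we have $q^*r=p^*s(r)$ for $r\in R$.

\begin{prop}\label{rank1}
\begin{enumerate}
\item[(i)] The intersection of $Z'$ with the diagonal is $\{d_s=0\}$. There are triangles $\De_s\to\nabla_s\to\one/d_s$ and $\one\to\Theta_s\to\nabla_s$.
\item[(ii)] $p_*\nabla_s=q_*\nabla_s=\calO_\calX$, and $\De_s\star\nabla_s\simeq\nabla_s\star\De_s\simeq\one$.
\item[(iii)] If $\langle\la,\bar\al_s^\vee\rangle=0$, then $\nabla_s\star\calO(\la)\simeq\calO(\la)\star\nabla_s$. If $\langle\la,\bar\al_s^\vee\rangle=1$, then $\calO(\la)\simeq\nabla_s\star\calO(s\la)\star\nabla_s$.
\item[(iv)] There is a triangle $\nabla_s\star\calO(-\bar\al_s)\to\calO(\bar\al_s)\star\De_s\to\one/(1-e^{a_s})$.
\end{enumerate}
\end{prop}

Before the proof we describe $\pi$. The adjoint quotient of the Levi subgroup of $\hP_s$ is $M^d$, with $M=\on{PGL}_2$ or $\on{PGL}_3$, and $\si$ permutes the factors cyclically. Let $\bbF\to\calY_s$ be the bundle of flag varieties of the factor containing $\al_s$. Over $g\in\hP_s\si$, the stack $\calX$ is the fixed locus of $g^d$ in $\bbF$. So $\pi$ is a smooth base change of the analogous map for $(M,\si^d)$. The map $f\mapsto(f,gf,\dots,g^{d-1}f)$ embeds $\bbF$ in the bundle with fiber $\hP_s/\hB$, and so extends $\calO(\la)$ to $\bbF$. We write $a=e^{a_s}$.

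In type $A_1$, $\bbF$ is a $\bbP^1$-bundle, and $\calO(\la)$ has degree $\langle\la,\bar\al_s^\vee\rangle$ on its fibers.

In type $A_2$, $\calO(\la)$ has bidegree $(l,l')$ with $2(l+l')=\langle\la,\bar\al_s^\vee\rangle$. Here we may replace $M$ by $\on{SL}_3$, because $1-\si^d$ is an automorphism of $\mu_3$. The pinned involution of $\on{SL}_3$ is given by a symmetric form, and a point of $M\si^d/M$ gives a nondegenerate bilinear form $b$ on a vector bundle of rank three. A flag $L\subset\Pi$ is fixed if and only if $\Pi$ is both the left and the right orthogonal of $L$. In a basis $e_1,e_2,e_3$ adapted to a fixed flag,
\begin{equation}\label{form}
b_{11}=b_{12}=b_{21}=0,\qquad b_{13},b_{22},b_{31}\text{ are units},\qquad b_{13}/b_{31}=a^{\pm1}.
\end{equation}
The fundamental weights and the simple roots of $\on{SL}_3$ all have the same image in the coinvariants. So both $L$ and $\Hom(\Pi/L,L)$ are isomorphic to $\calO(-\bar\al_s)$ on $\calX$.

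\begin{proof}
(i) The relative cotangent complex of a fixed locus is the cone of an endomorphism of a vector bundle. So the relative dualizing complexes of $\pi$ and $p$ are trivial. Up to a unit, the determinant of this endomorphism is $1-a$ in type $A_1$. It is $(1-a)(1+a)$ in type $A_2$, because the pinned involution exchanges the simple root spaces and acts by $-1$ on the highest one. In both cases it is $d_s$. In particular $Z$ is generically reduced, hence reduced.

Let $\mathbb D=\mathrm R\mathcal Hom(-,\calO_Z)$. Since $\calO_Z\simeq p^!\calO_\calX$, we have $\mathbb D(\delta_*\calO)\simeq\delta_*\calO$. This sheaf is the annihilator of $\De_s$ in $\calO_Z$, which is the ideal of $Z'$. So we get the second triangle, and also $\mathbb D\De_s=\nabla_s$. Near the diagonal, let $x_j$ be fiber coordinates on $\calX\times_{\calY_s}\bbF$ which vanish on the diagonal. Then $Z$ is defined by a regular sequence $f_i=\sum m_{ij}x_j$, and the annihilator of $(x_j)$ in $\calO_Z$ is generated by $\det(m_{ij})$ \cite[\S2.3]{BH}. On the diagonal this is the determinant just computed. The rest of (i) follows.

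(ii) Each geometric fiber of $\pi$ is a closed subscheme of $\bbP^1$ or of the plane conic $b(v,v)=0$. This equation is not identically zero, since a nondegenerate form of odd rank is not alternating. So the structure sheaves of the fibers have no higher cohomology, and $R^j\pi_*\calO=0$ for $j>0$. The perfect complex $\pi_*\calO$ is self-dual, so it is a vector bundle. Its rank is two, because a generic element of $\hT\si$ fixes exactly two points of $\hP_s/\hB$. By base change $p_*\calO_Z=\calO\oplus p_*\De_s$ is a bundle of rank two. So $p_*\De_s$ and its dual $p_*\nabla_s$ are line bundles. The latter is an algebra, so it is $\calO$, and then $p_*\De_s\simeq\calO$.

It follows that $\De_s\star\Theta_s=p^*p_*\De_s\simeq\Theta_s$. So $\De_s\star\nabla_s$ is the cone of a map $\De_s\to\Theta_s$. As $\Hom(\De_s,\Theta_s)=\Ga(\nabla_s)=\Ga(\calX,\calO)$, this map is $p^*r$ times the inclusion, for some $r\in R$. Thus $p_*(\De_s\star\nabla_s)\simeq\calO\oplus\on{cone}(r)$. But also
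\[p_*(\De_s\star\nabla_s)=p_*(\De_s\otimes q^*p_*\nabla_s)\simeq\calO.\]
So $r$ is a unit, and $\De_s\star\nabla_s\simeq\one$. The other statements follow by exchanging the two factors of $Z$.

(iii) If $\langle\la,\bar\al_s^\vee\rangle=0$, then $\calO(\la)$ is pulled back from $\calY_s$. (In type $A_2$ we use that the difference of the two fundamental weights gives a trivial bundle on $\calX$.) This proves the first relation. If $\langle\la,\bar\al_s^\vee\rangle=1$, we are in type $A_1$. Let $J$ be the invertible ideal of the diagonal in $\bbF\times_{\calY_s}\bbF$. Then $\De_s=J\calO_Z\simeq J|_{Z'}$. The bundle $J$ has bidegree $(-1,-1)$ on the fibers and restricts to $\calO(-\bar\al_s)$ on $\calX$. So $J|_Z\simeq p^*\calO(\la-\bar\al_s)\otimes q^*\calO(-\la)$. Thus $\De_s\simeq\calO(s\la)\star\nabla_s\star\calO(-\la)$, which is the second relation.

(iv) We will find a map $f:p^*\calO(-\bar\al_s)\otimes q^*\calO(-\bar\al_s)\to\De_s$ on $Z$, invertible off the diagonal, with cokernel $\delta_*\calO(-\bar\al_s)/(1-a)$. It factors through the restriction to the integral stack $Z'$, where it is injective. Twisting by $p^*\calO(\bar\al_s)$ then gives the triangle.

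In type $A_1$ we take $f:J^2|_Z\to J\calO_Z$. Its cokernel is the sheaf of differentials of $\pi$, which is $\calO(-\bar\al_s)/(1-a)$.

In type $A_2$ we take the pairing $f=b:p^*L\otimes q^*L\to\calO_Z$. It vanishes on the diagonal. It is invertible elsewhere, as two distinct fixed flags are opposite. Near the diagonal, choose a basis as in \eqref{form} for the first flag, and let $v=e_1+xe_2+ye_3$ span the second line. Then $f=b_{13}y$. The equations of $Z$ say that $b(v,v)=0$ and that the covectors
\begin{align*}
b(v,-)&=(yb_{31},\ xb_{22}+yb_{32},\ b_{13}+xb_{23}+yb_{33}),\\
b(-,v)&=(yb_{13},\ xb_{22}+yb_{23},\ b_{31}+xb_{32}+yb_{33})
\end{align*}
are proportional. Modulo $y$, they generate the ideal $(x^2,(b_{31}-b_{13})x)$. So $\De_s/(f)$ is free of rank one over $\calO_\calX/(1-a)$, with generator $x$. Intrinsically, it is $\Hom(\Pi/L,L)/(1-a)$, as required.
\end{proof}

\section{Weights, generation and the braid relations}\label{weights}

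In this section we prove (H1)--(H3) for $\Coh(\calS)$. Let $\nu:\bbG_m\to\hT^\si$ be the sum of the positive coroots of $\hG$. By weights we mean the weights of $\nu$. The stack $\hT\si/\hT$ is a $\hT^\si$-gerbe over $\Spec R$. So every complex on it has the form $\bigoplus_{\la\in\La}\calO(\la)\otimes_RM_\la$, and the summand indexed by $\la$ has weight $\langle\la,\nu\rangle$.

We will use the following form of Nakayama's lemma. Let $\calA$ be a $\hT^\si$-equivariant commutative dg algebra over $\calO(\hT)$, freely generated by finitely many eigenvectors in cohomological degrees $0$ and $-1$. Assume that their weights are all positive or all negative. Let $M$ be an equivariant dg module, bounded above and with finitely generated cohomology groups, and put $\bar M=M\otimes^L_\calA\calO(\hT)$.

\begin{lem}\label{Nakayama}
If $\bar M=0$, then $M=0$. If $\bar M$ has weights $\le0$, then $M$ is quasi-isomorphic to a semi-free module whose generators have weights $\le0$.
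\end{lem}
\begin{proof}
For the first assertion, apply the graded Nakayama lemma to the top cohomology. For the second, take $M$ semi-free, with finitely many generators in each degree. In the positive case, the generators of weight $\le0$ span a dg submodule, and the quotient is acyclic by the first assertion. In the negative case, the generators of weight $>0$ span a dg submodule, which is acyclic for the same reason.
\end{proof}

\begin{lem}\label{solvable}
Let $\hK=\hB_w$, and let $i:\hT\si/\hT\to\hK\si/\hK$ be the natural map.
\begin{enumerate}
\item[(i)] Let $\calF$ be a bounded above complex on $\hK\si/\hK$ with coherent cohomology. If $i^*\calF$ has weights $\le0$, then $\RHom(\calF,\calO)\simeq\RHom(i^*\calF,\calO)$.
\item[(ii)] The line bundles $\calO(\la)$ generate $\Coh(\hK\si/\hK)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The coordinates on the unipotent radical $U$ of $\hK$ have positive weights. By Lemma \ref{Nakayama}, the complex $M=\RHom_{\calO(\hK\si)}(\calF,\calO)$ has weights $\ge0$, and its weight zero part is that of the dual of $i^*\calF$. The Hochschild complex $M\otimes\calO(U)^{\otimes\bullet}$ shows that $\RG(U,M)$ and $M$ have the same weight zero part. Now take $\hT$-invariants.

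(ii) The stack is regular, so any object $\calF$ is perfect. Let $\calF'$ be the pullback to $\hK\si/\hK$ of the part of highest weight of $i^*\calF$. It lies in the category generated by the $\calO(\la)$. By (i), applied to $\calF\otimes\calF'^\vee$, the projection $i^*\calF\to i^*\calF'$ lifts to a map $\calF\to\calF'$. The fiber of this map has fewer weights. We conclude by induction, since $i^*$ is conservative.
\end{proof}

\begin{cor}\label{generation}
The objects $\calO(\la)\star\Theta_{s_1}\star\cdots\star\Theta_{s_l}$, with $s_j\in S_0$, generate $\Coh(\calS)$. The same holds after base change to any field.
\end{cor}
\begin{proof}
We use induction on closed unions of strata. Let $\calS_w$ be a stratum of such a union $\calS'$ with $w$ maximal, and let $\calS''=\calS'\setminus\calS_w$. The quotient of $\Coh(\calS)$ by the complexes supported on $\calS''$ is $\Coh(\calS\setminus\calS'')$. There the complexes supported on $\calS_w$ are generated by the line bundles $\calO(\la)$ on $\calS_w$, by d\'evissage and Lemma \ref{solvable}. Now let $w=s_1\cdots s_l$ be reduced. The product of the $\Theta_{s_j}$ is the direct image of $\calO$ under $L_\si$ of the multiplication map
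\[\hB\backslash\hP_{s_1}\times^{\hB}\cdots\times^{\hB}\hP_{s_l}/\hB\to\hB\backslash\hG/\hB.\]
This map lands in the closure of the cell of $w$, and it is an isomorphism over that cell. So the product is supported on $\bigcup_{v\le w}\calS_v$, and it restricts to $\calO_{\calS_w}$ away from the smaller strata. This gives the induction step, if we use unions indexed by Bruhat order ideals. The argument is the same over a field.
\end{proof}

For $w\in W_0$ let $i_w:\hT\si/\hT\to\calS_w\to\calS$ be the natural map. We say that $\calF\in\Coh(\calS)$ has \emph{weights $\le0$} if all the $i_w^*\calF$ do. Let $\Phi_w(\calF)$ be the $\hT^\si$-invariant part of the pullback of $i_w^*\calF$ to $\hT\si$. It is a complex of $\calO(\hT)$-modules. The following is the main estimate.

\begin{prop}\label{estimate}
Let $\calF$ have weights $\le0$, and let $s\in S_0$. Then $\calF\star\Theta_s$ has weights $\le0$, and $\Phi_w(\calF\star\Theta_s)\simeq\Phi_{ws}(\calF\star\Theta_s)$. If $w<ws$, there is a triangle
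\[\Phi_{ws}(\calF)\to\Phi_w(\calF\star\Theta_s)\to\Phi_w(\calF),\]
whose second map is induced by $\Theta_s\to\one$. In particular $\Phi_w(\calF\star\De_s)\simeq\Phi_{ws}(\calF)$.
\end{prop}
\begin{proof}
We have $\calF\star\Theta_s=\varpi^*\varpi_*\calF$, where $\varpi:\calS\to\calX\times_\calY\calY_s$. Assume $w<ws$. Let $\calZ$ be the derived scheme of pairs $(g,f)\in\hT\si\times\dot w\hP_s/\hB$ with $gf=f$. By base change, the pullbacks of $\calF\star\Theta_s$ to $\hT\si$ along $i_w$ and along $i_{ws}$ are both equal to $\RG(\calZ,\calF)$.

Consider the Bruhat decomposition of $\dot w\hP_s/\hB$ whose open cell contains $\dot w$. Only two cells are $\si$-stable, namely the open cell and the point $\dot w\dot s$. So $\calZ$ is the union of an open part $\calZ^\circ$ and a closed subset $\calZ^1=\hT\si\times\{\dot w\dot s\}$, and there is a triangle
\[\RG_{\calZ^1}(\calZ,\calF)\to\RG(\calZ,\calF)\to\RG(\calZ^\circ,\calF).\]

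On the big cell around either of the two points, choose root coordinates $x_1,\dots,x_l$. The ring of functions of $\calZ$ there is the Koszul complex
\[\calA=\calO(\hT)[x_1,\dots,x_l]\otimes\textstyle\bigwedge(\zeta_1,\dots,\zeta_l),\qquad d\zeta_j=g^*x_j-x_j.\]
The variables $x_j$ and $\zeta_j$ have the same $\hT^\si$-character. Since $w<ws$, their weights are negative around $\dot w$ and positive around $\dot w\dot s$. In both cases Lemma \ref{Nakayama} represents $\calF$ by a semi-free $\calA$-module with generators of weights $\le0$.

Around $\dot w$, the algebra $\calA$ has weights $\le0$, with weight zero part $\calO(\hT)$. So $\RG(\calZ^\circ,\calF)$ has weights $\le0$, and its weight zero part maps isomorphically to that of $i_w^*\calF$.

Around $\dot w\dot s$, we have
\[\RG_{\calZ^1}(\calA)=(x_1\cdots x_l)^{-1}\calO(\hT)[x_1^{-1},\dots,x_l^{-1}]\otimes\textstyle\bigwedge(\zeta_1,\dots,\zeta_l)[-l].\]
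This also has weights $\le0$. Its weight zero part is freely generated by $\zeta_1\cdots\zeta_l/x_1\cdots x_l$, which is $\hT^\si$-invariant and lies in cohomological degree zero. So $\RG_{\calZ^1}(\calZ,\calF)=\calF\otimes_\calA\RG_{\calZ^1}(\calA)$ has weights $\le0$, and its weight zero part is that of $i_{ws}^*\calF$. Taking $\hT^\si$-invariants finishes the proof.
\end{proof}

The complex $i_w^*\one$ vanishes for $w\ne e$. For $w=e$ it is $\calO(\hT)\otimes^L_\calA\calO(\hT)$, where $\calA$ is the analogous Koszul complex for the big cell of $\hG/\hB$. Its variables have negative weights. So $\one$ has weights $\le0$, and $\Phi_e(\one)=\calO(\hT)$.

Let $\calD\subset\Coh(\calS)$ be the thick subcategory generated by all products of the $\Theta_s$, including $\one$. It is monoidal and contains the $\De_s$ and $\nabla_s$. By Proposition \ref{estimate}, its objects have weights $\le0$. For $\calF\in\calD$, let $M_0$ be the component $\la=0$ of $i_e^*\calF$. Then Lemma \ref{solvable} gives
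\begin{equation}\label{trace}
\RHom(\calF,\one)=\RHom(\delta^*\calF,\calO)=\RHom_R(M_0,R),\qquad M_0\otimes_R\calO(\hT)=\Phi_e(\calF).
\end{equation}
The ring $R$ is regular, and $R\to\calO(\hT)$ is faithfully flat. So $\RHom(\calF,\one)=0$ if and only if $\Phi_e(\calF)=0$. Also $\RHom(\one,\one)=R$.

\begin{prop}\label{braid}
Let $w=s_1\cdots s_l$ be a reduced expression in $W_0$. Then $\De_{s_1}\star\cdots\star\De_{s_l}$ depends only on $w$, up to isomorphism. Denote it by $\De_w$. If $w\ne e$, then $\RHom(\De_w,\one)=0$.
\end{prop}
\begin{proof}
Say that $\calF\in\calD$ is \emph{concentrated at $x$} if $\Phi_x(\calF)\simeq\calO(\hT)$ and the other $\Phi_v(\calF)$ vanish. We claim that then $\calF\star\De_s$ (if $xs>x$) or $\calF\star\nabla_s$ (if $xs<x$) is concentrated at $xs$. By the two triangles for $\Theta_s$, we have
\begin{equation}\label{three}
\Phi_v(\calF\star\De_s)\simeq\Phi_v(\calF\star\Theta_s)\simeq\Phi_v(\calF\star\nabla_s)\quad\text{whenever }\Phi_v(\calF)=0.
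\end{equation}
With Proposition \ref{estimate}, this shows that all three vanish for $v\notin\{x,xs\}$, and are $\calO(\hT)$ for $v=xs$. It remains to treat $v=x$. If $xs>x$, then $\Phi_x(\calF\star\De_s)\simeq\Phi_{xs}(\calF)=0$. If $xs<x$, then $\Phi_x(\calF\star\nabla_s)\simeq\Phi_{xs}(\calF\star\nabla_s\star\De_s)=\Phi_{xs}(\calF)=0$. This proves the claim.

Hence $\De_{s_1}\star\cdots\star\De_{s_l}$ is concentrated at $w$, and the vanishing follows from \eqref{trace}. If $w=s'_1\cdots s'_l$ is another reduced expression, then
\[\calF=\De_{s_1}\star\cdots\star\De_{s_l}\star\nabla_{s'_l}\star\cdots\star\nabla_{s'_1}\]
is concentrated at $e$. By \eqref{trace}, $\RHom(\calF,\one)$ is an invertible $R$-module, which is free because $R$ is factorial. Let $\calG$ be the cone of a generator $\calF\to\one$. Then $\RHom(\calG,\one)=0$, so $\Phi_v(\calG)=0$ for all $v$. By Proposition \ref{estimate} and \eqref{three}, the same holds for $\calG\star\calE^{-1}$, where $\calE$ is any product of objects $\De_s$. Thus $\RHom(\calG,\calE)=0$. These $\calE$ generate $\calD$, so $\calG=0$ and $\calF\simeq\one$.
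\end{proof}

By Propositions \ref{rank1} and \ref{braid}, Lemma \ref{Bernstein} applies to $\sT_s=\nabla_s$ and $\sY^\la=\calO(\la)$, in the group of isomorphism classes of invertible objects. For all $w\in\tW$ we define $\nabla_w=\sT_w$ and $\De_w=(\nabla_{w^{-1}})^{-1}$.

\begin{prop}\label{H123}
These objects of $\Coh(\calS)$ satisfy {\rm(H1)}, {\rm(H2)} and {\rm(H3)}.
\end{prop}
\begin{proof}
(H1) follows from Lemma \ref{Bernstein} and Corollary \ref{generation}. For $s\in S_0$, (H2) is Proposition \ref{rank1}(i). For $t_\theta s_\theta$, conjugate the triangle of Proposition \ref{rank1}(iv) by $\nabla_{s_1}\star\cdots\star\nabla_{s_l}$, as in Lemma \ref{Bernstein}. This conjugation acts on $R$ by $s_1\cdots s_l$, so it carries $1-e^{a_s}$ to $d_{t_\theta s_\theta}$.

We have proved (H3) for $w\in W_0$. Otherwise $w^{-1}\in W_0t_\la W_0$, with $\la\ne0$ dominant. Then $\De_w\simeq\calE\star\calO(-\la)\star\calE'$, where $\calE$ and $\calE'$ are invertible objects of $\calD$. Conjugating by $\calE$, we get
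\[\RHom(\De_w,\one)\simeq\RHom(\calF,\one),\qquad\calF=\calO(-\la)\star\calE'\star\calE.\]
If $\langle\la,\nu\rangle>0$, then $i_e^*\calF$ has negative weights, and this complex vanishes by Lemma \ref{solvable}. If $\langle\la,\nu\rangle=0$, then $t_\la$ has length zero, so $\la$ has nonzero image in $\Omega$. Now $\Omega$ is the character group of $Z(\hG)^\si$, which acts on every complex on $\calS$. It acts trivially on $\calD$, and by $-\la$ on $\calF$. So the complex vanishes in this case too.
\end{proof}

\section{Identification of the Coxeter slice with $\Spec\bR$}\label{slice}

It remains to construct $\V$ on the coherent side. Let $x_j:\bbG_a\to\hB$ be the root subgroup of $-\al_j$. Let $\dot r_j$ be the lift of $r_j$ such that
\begin{equation}\label{SL2}
x_j(y)\in\hU^+\dot r_j\al_j^\vee(y)\hU^+\qquad(y\in\bbG_m),
\end{equation}
and let $\dot c=\dot r_1\cdots\dot r_n$. Put
\[\calK=(\hB^+\dot c\si\hB^+)/\hU^+,\qquad D=\hB\si\cap\hB^+\dot c\si\hB^+,\]
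where $\hU^+$ acts by conjugation. The torus $\hT$ acts on both by conjugation, and there is a natural map $\calK/\hT\to\calY$. The next lemma is an analogue of a result of Lusztig on Coxeter varieties \cite[\S2]{Lu}.

\begin{lem}\label{Coxeter}
The derived fiber product $\calX\times_\calY\calK$ is the scheme $D$. The map $(y_1,\dots,y_n,t)\mapsto x_1(y_1)\cdots x_n(y_n)\si t$ is an isomorphism $\bbG_m^n\times\hT\simeq D$.
\end{lem}
\begin{proof}
Let $g$ be a geometric point of $\hB^+\dot c\si\hB^+$, and let $B'$ be a Borel subgroup normalized by $g$. There is a unique chain of Borel subgroups $\hB^+=B_0,B_1,\dots,B_n=g\hB^+g^{-1}$ such that $(B_{j-1},B_j)$ is in relative position $r_j$. Let $v_j\in W$ be the relative position of $(B',B_j)$. Then $v_n=\si(v_0)$. For each $j$, either $v_j=v_{j-1}r_j$, or $v_j=v_{j-1}>v_{j-1}r_j$. Let $J$ be the set of indices of the first kind. Then $c_J\si=v_0^{-1}\si v_0$. Comparing the dimensions of the fixed spaces by \eqref{fixed}, we find $J=\emptyset$. So $v_0$ is $\si$-fixed and $v_0r_j<v_0$ for all $j$. Thus $v_0$ is the longest element, and all the $B_j$ are opposite to $B'$.

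The Borel subgroups opposite to $\hB^+$ form one free $\hU^+$-orbit, which is open. So the fiber product is the derived intersection of $\hB\si$ and $\hB^+\dot c\si\hB^+$ in $\hG\si$. These two smooth subschemes are stable under left multiplication by $\hB$ and by $\hB^+$ respectively, so they meet transversally.

Now let $g$ be a point of $D$ over any ring. The chain $B_j$ is defined over this ring. Each $B_j$ is opposite to $\hB$, since this is an open condition. By induction, $B_j$ is the conjugate of $\hB^+$ by $x_1(y_1)\cdots x_j(y_j)$, for unique units $y_1,\dots,y_j$. Taking $j=n$ gives the second assertion.
\end{proof}

Let $h:\calK\to\hT$ be the map defined by $g\in\hU^+\dot c\si h(g)\hU^+$. Put $\be_j=r_n\cdots r_{j+1}\al_j$. By \eqref{SL2}, on $D$ we have
\[h=t\cdot\si^{-1}\Bigl(\prod_j\be_j^\vee(y_j)\Bigr).\]
The $\be_j^\vee$ form a basis of $\bigoplus\bbZ\al_j^\vee$, which is dual to $P^\si$. We therefore get a ring isomorphism
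\begin{equation}\label{ring}
\bR\simeq\calO(D),\qquad e^{(x,p)}\mapsto x(h)\prod_jy_j^{-\langle p,\be_j^\vee\rangle}.
\end{equation}
For $x\in\X^\si$ it sends $e^{(x,\bar x)}$ to $x(t)$. So on $R$ it is the pullback from $\calX$. The function $x(h)$ has $\hT$-weight $(1-c\si)x=\deg(x,0)$, and $R$ has weight zero. The subgroup
\[\Ga'=(\X\oplus0)+\X^\si\subset\Ga\]
has finite index, and all monomials are eigenvectors of $\hT$. Hence \eqref{ring} respects the gradings.

The derived scheme $\calS\times_\calY\calK=D\times_\calK D$ is affine, because $\calK$ has affine diagonal. For $\calF\in\Coh(\calS)$ we define
\[\RV(\calF)=\RG(D\times_\calK D,\calF),\qquad\V=H^0\RV.\]
By base change, $\RV$ is a monoidal functor to the derived category of graded $\bR$-bimodules.

\begin{prop}\label{coherent}
The functor $\V$ satisfies {\rm(H4)}. Thus $\Coh(\calS)$ has a Hecke structure.
\end{prop}
\begin{proof}
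Clearly $\RV(\calO(\la))\simeq\bR_{t_\la}$. As $\RV$ is monoidal, it suffices to show that $\RV(\nabla_s)\simeq\bR_s$ for $s\in S_0$. By Proposition \ref{rank1}(ii) and base change, both projections from the affine derived scheme $Z'\times_\calY\calK$ to $D$ are isomorphisms. So it is the graph of a $\hT$-equivariant automorphism $s_D$ of $D$ over $\calK$. We must show that $s_D^*=s$ on $\bR$.

The automorphism $s_D^*$ fixes the functions $x(h)$, which come from $\calK$, and it acts by $s$ on $R$. So $s_D^*e^\ga=e^{s\ga}$ for $\ga\in\Ga'$. The units of $\bR$ are the elements $\pm e^\ga$, and $\Ga$ is torsion free. Hence $s_D^*e^\ga=\pm e^{s\ga}$ for all $\ga\in\Ga$. To find the sign, let $o\in D(\bbZ)$ be the point where $t$ and all the $y_j$ equal $1$. Then $e^\ga(o)=1$ for all $\ga$, and in particular $d_s(o)=0$. By Proposition \ref{rank1}(i), the diagonal point $(o,o)$ lies on the graph of $s_D$. So $s_D(o)=o$, and all the signs are $+1$.
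\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{constructible}, \ref{H123} and \ref{coherent}, both categories have Hecke structures. So Theorem \ref{uniqueness} gives the equivalence. It matches the objects $\nabla_w$, and on the coherent side $\nabla_{t_\la}=\calO(\la)$ for dominant $\la$. It also matches the $s$-tilting objects, and $\Theta_s$ is $s$-tilting by Proposition \ref{rank1}(i).
\end{proof}

\section{Application to twisted affine flag varieties}\label{application}

We now prove Corollary \ref{flag}. Let $k$ be a field or $\bbZ$, and put $R_k=R\otimes k$. Let $\calH_{G,k}$ be defined as $\calH_G$, with sheaves of $k$-modules. On both sides of Theorem \ref{main}, $\RHom$ commutes with extension of scalars to $k$. The images of the $\De_w$ generate $\calH_{G,k}$, and by Corollary \ref{generation} they generate $\Coh(\calS_k)$. So we get a monoidal equivalence
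\begin{equation}\label{overk}
\calH_{G,k}\simeq\Coh(\calS_k).
\end{equation}
It is the identity on the subcategory generated by the unit, which consists of the perfect complexes over $R_k$. Hence it matches the algebra objects $\one_\chi=\one\otimes_{R_k,\chi}k$. It therefore matches their categories of right modules, and also the categories of $(\one_{\chi'},\one_\chi)$-bimodules.

On the coherent side $\one_\chi=\delta_*\calO_{\calX_\chi}$. The two fiber products in Corollary \ref{flag} are derived closed substacks of $\calS_k$, and a complex on either of them is coherent if and only if its direct image is. So their categories of coherent complexes are the categories of modules and of bimodules in $\Coh(\calS_k)$.

On the constructible side $\one_\chi$ is the rank one local system on $A$ with monodromy $\chi$. Work first with sheaves subject to no finiteness condition. The forgetful functor from $(A,\chi)$-equivariant sheaves to sheaves locally constant along the $A$-orbits is conservative and preserves colimits. Its left adjoint is $!$-averaging, and the resulting monad is convolution with $\one_\chi$. By the Barr--Beck theorem, equivariant sheaves are the modules over $\one_\chi$. The monodromy acts through $\chi$ on the cohomology of the stalks of such a sheaf. So the underlying sheaf belongs to $\calH_{G,k}$ exactly when it is constructible with support in finitely many double cosets. The same holds for equivariance on both sides. Corollary \ref{flag} now follows from \eqref{overk}.\qed

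\end{document}
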